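\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Baum--Connes conjecture for groups with rapid decay]{The finite part of operator $K$-theory and the Baum--Connes conjecture for groups with rapid decay}
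\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum--Connes conjecture for every countable group with property (RD), and more generally for every countable group with subexponential decay. No geometric hypothesis is made. For these groups, the finite parts of the $K$-theory of the maximal and reduced $C^*$-algebras are free abelian, with one generator for each conjugacy class of finite cyclic subgroups. This gives lower bounds for the structure group $S(M)$ and the group $P(M)$ of positive scalar curvature metrics.

The main step holds for all countable groups. We show that the assembly map is an isomorphism, with arbitrary coefficients, for the completion of the group algebra in the norm $a\mapsto\norm{\lambda(|a|)}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper computes the finite part of operator $K$-theory for all groups with rapid decay, and applies the computation to manifolds. The computation comes from a stronger result, which is our main theorem: every countable group with rapid decay satisfies the Baum--Connes conjecture.

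Let $M$ be a closed oriented manifold with fundamental group $G$. The structure group $S(M)$ classifies manifolds equipped with a homotopy equivalence to $M$. If $M$ is spin, has dimension at least $5$ and admits positive scalar curvature, the concordance classes of such metrics give an abelian group $P(M)$. Weinberger and Yu \cite{WY} bound the ranks of both groups by means of the torsion of $G$. An element $g$ of order $n$ gives the projection
$$p_g=\tfrac1n(e+g+\dots+g^{n-1})\in\C G.$$
The classes $[p_g]$ generate the \emph{finite parts} $K_0^{fin}(C^*G)$ and $K_0^{fin}(C^*_rG)$ of the $K$-theory of the maximal and reduced $C^*$-algebras.

Let $\mathcal F_G$ be the number of conjugacy classes of finite cyclic subgroups of $G$, including the trivial subgroup. Both finite parts have rank at most $\mathcal F_G$. One way to get lower bounds is to extend the trace associated with a conjugacy class to a smooth subalgebra of $C^*_rG$. Gong \cite{Gong} did this for classes of polynomial growth in groups with property (RD), and Samurka\c{s} \cite{Sam} removed the hypothesis (RD). Here we keep (RD) and remove the growth hypothesis. We do not extend any trace. We compute the whole $K$-theory of the following algebra.

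Throughout, $G$ is a countable group, $\lambda$ is its regular representation, and $H=\ell^2(G;\R)$ carries the left translation action. All $G$-$C^*$-algebras are separable.

\begin{Def}\cite{Laf}
Let $D$ be a $G$-$C^*$-algebra. For a finite sum $a=\sum a_gu_g$ in the algebraic crossed product, put
$$|a|=\sum_g\norm{a_g}\,g\in\C G,\qquad \norm a=\norm{\lambda(|a|)}.$$
The completion is a Banach algebra $\A(G,D)$. We write $\A(G)=\A(G,\C)$.
\end{Def}

\begin{Def}
An \emph{equivariant family} from $D$ to $D'$ consists of $*$-homomorphisms $\beta_\xi:D\to D'$, for $\xi\in H$, such that $g(\beta_\xi(a))=\beta_{g\xi}(g(a))$. An element $a\in D$ is \emph{regular} if $\xi\mapsto\beta_\xi(a)$ is Lipschitz on $H$ and smooth on every finite dimensional subspace.
\end{Def}

The regular elements form a $G$-invariant subalgebra, and $\beta_0$ is equivariant. Everything else rests on the next result.

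\begin{Th}\label{framework}
Let $(\beta_\xi)$ be an equivariant family from $D$ to $D'$ whose regular elements are dense. If $\beta_\xi=0$ for every unit vector $\xi$, then
$$(\beta_0)_*:K_*(\A(G,D))\to K_*(\A(G,D'))$$
is zero.
\end{Th}

Lafforgue \cite{Laf} factors the Baum--Connes map \cite{BCH} through $K_*(\A(G,D))$. Applying Theorem \ref{framework} to the Bott homomorphisms of a Hilbert space, we obtain:

\begin{Th}\label{unconditional}
For every countable group $G$ and every $G$-$C^*$-algebra $D$, Lafforgue's assembly map
$$\mu_D:\Ktop_*(G;D)\to K_*(\A(G,D))$$
is an isomorphism.
\end{Th}

\begin{Def}
The group $G$ has \emph{subexponential decay} if it has a length function such that, for every $\epsilon>0$, there is $C_\epsilon$ with
$$\norm{\lambda(a)}\le C_\epsilon\exp(\epsilon\rho)\norm a_2$$
for all $\rho$ and all $a\in\C G$ supported in the ball of radius $\rho$.
\end{Def}

Property (RD) \cite{Jol} is the same condition with a polynomial in $\rho$ as the factor. Our main result is the following.

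\begin{Th}\label{main}
Let $G$ be a countable group with subexponential decay, for example a group with property (RD).
\begin{enumerate}
\item The Baum--Connes map $\mu_r:\Ktop_*(G)\to K_*(C^*_rG)$ is an isomorphism.
\item We have
$$K_0^{fin}(C^*_rG)\cong K_0^{fin}(C^*G)\cong\bigoplus_{i=1}^{\mathcal F_G}\Z,$$
and each finite part meets the image of $K_0^G(EG)$ exactly in $\Z[1]$.
\end{enumerate}
\end{Th}

Earlier results combine (RD) with a second hypothesis. Connes and Moscovici \cite{CM} prove the Novikov conjecture when the cohomology has polynomial growth. Lafforgue \cite{Laf} proves Theorem \ref{unconditional} for groups with suitable proper actions, for example on strongly bolic spaces, and deduces the Baum--Connes conjecture for those among them that have (RD). Our passage from Theorem \ref{unconditional} to Theorem \ref{main}(1) is his. Alekseev and Finn-Sell \cite{AF} treat lacunary hyperbolic groups with (RD) whose injectivity radii grow fast.

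Some hypothesis is needed in Theorem \ref{main}(1): by the recent examples of OpenAI \cite{OA1,OA2}, the map $\mu_r$ can fail to be injective and can fail to be surjective. Coefficients cannot be added either, because some groups with (RD) contain expanders \cite{AF}, and the obstruction of \cite{HLS} applies to them. We do not settle the conjecture of Weinberger and Yu on $K_0^{fin}(C^*G)$ for arbitrary groups.

Together with the results of \cite{WY}, Theorem \ref{main} gives:

\begin{Cor}\label{manifolds}
Let $M$ be a closed oriented manifold whose fundamental group $G$ has subexponential decay.
\begin{enumerate}
\item If $\dim M=4k-1$ with $k>1$, then $S(M)$ has rank at least $\mathcal F_G-1$.
\item Let $M$ be smooth and spin, with a metric of positive scalar curvature. Then $P(M)$ has rank at least $\mathcal F_G-1$ if $\dim M=2k-1$ with $k>2$, and at least $\mathcal F_G$ if $\dim M=4k-1$ with $k>1$.
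\end{enumerate}
\end{Cor}

Surjectivity has a consequence for groups without torsion.

\begin{Cor}\label{kadison}
If $G$ is torsion-free and has subexponential decay, then $0$ and $1$ are the only idempotents in $C^*_rG$.
\end{Cor}

Several ideas in the proofs are borrowed. Transfer along an action up to homotopy, and averaging along a flow, come from work on the Farrell--Jones conjecture, in particular from Bartels and L\"uck \cite{BL}. Infinite dimensional Bott periodicity is due to Higson, Kasparov and Trout \cite{HKT,HK}. The proper space in Lemma \ref{proper} imitates one of Kasparov and Skandalis \cite{KS}. Lemma \ref{cover} uses Maurey's empirical method \cite{Pis}, and Lemma \ref{flatten} was suggested by the relation between entropy and mean square error in \cite{GSV}. We were also guided by the principle that chains made of short steps have unexpectedly small dimension, which we recall from OpenAI's work on the Bass conjecture. No result of that work is used. The new ingredients are the trace norm estimate of Theorem \ref{control} and its use in Lemma \ref{words}, where it replaces a bound on dimension.

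The remaining four sections are arranged as follows.
\begin{itemize}
\item Section 2 defines control maps and derives Theorem \ref{framework} from their existence.
\item Section 3 constructs control maps for every countable group. It uses no $K$-theory.
\item Section 4 proves Theorems \ref{unconditional} and \ref{main}, and the two corollaries.
\item Section 5 gives permanence properties and examples of subexponential decay.
\end{itemize}

\section{Proof of Theorem \ref{framework}}

If $0\le f\le f'$ coefficientwise in $\C G$, then $\norm{\lambda(f)}\le\norm{\lambda(f')}$. We use this freely. We also need the following formal properties.

\begin{Lemma}\label{formal}
The functor $D\mapsto K_*(\A(G,D))$ factors through $KK^G$, and it takes equivariant extensions to six-term exact sequences.
\end{Lemma}

\begin{proof}
The first assertion is in \cite[\S1.6]{Laf}. Let $J\subseteq D$ be an invariant ideal. A finite sum $a$ over $D/J$ lifts to one over $D$ with the same $|a|$, so $\A(G,D)\to\A(G,D/J)$ is onto. Truncation to a finite subset of $G$ is contractive, so every element is the limit of its truncations. An element of the kernel has all its coefficients in $J$, and therefore lies in $\A(G,J)$.
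\end{proof}

\subsection{Control Maps}

Let $S\subseteq G$ be a finite symmetric set containing $e$, and let $R\ge12$ be an integer. Put
$$V=\bigoplus_{j=1}^R\R^{S^j}.$$
We call the entries of $z=(z_1,\dots,z_R)\in V$ its \emph{slots}, and regard them as finitely supported functions on $G$. They record the last $R$ positions of a point moving in $G$, as seen from its present position. For $g,x\in S$ and $t\in[0,1]$, define affine maps $V\to V$ by
\begin{align*}
\phi_g(z)&=(\delta_e,g^{-1}z_1,\dots,g^{-1}z_{R-1}),\\
\phi^t_{g,x}(z)&=(1-t)\phi_g(z)+t\,(\delta_e,\delta_x,g^{-1}z_1,\dots,g^{-1}z_{R-2}).
\end{align*}
We call $\phi^t_{g,x}$ a \emph{move}. If $g,h,gh\in S$, then
\begin{equation}\label{ends}
\phi^0_{gh,h^{-1}}=\phi_{gh},\qquad \phi^1_{gh,h^{-1}}=\phi_h\circ\phi_g.
\end{equation}
The first $j$ slots of $\phi^t_{g,x}(z)$ depend only on the first $j-1$ slots of $z$. So a composite of $R$ moves is a constant map.

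\begin{Def}
A \emph{history} is a map $z:[0,1]^R\to V$ of the form
$$z(t)=\phi^{t_1}_{g_1,x_1}\circ\dots\circ\phi^{t_R}_{g_R,x_R}(0).$$
For a smooth map $\varphi:[0,1]^R\to H$, let $\nabla\varphi(t):\R^{R+1}\to H$ be the linear map with columns
$$(\partial_l-\partial_{l+1})\varphi(t),\qquad 0\le l\le R,$$
where $\partial_l=\partial/\partial t_l$ for $1\le l\le R$, and $\partial_0=\partial_{R+1}=0$.
\end{Def}

We write $\norm\cdot_{\tr}$ and $\norm\cdot_{HS}$ for the trace and Hilbert--Schmidt norms.

\begin{Def}
An \emph{$\eta$-control map} is a smooth map $F$ from $V$ to the unit sphere of a finite dimensional subspace of $H$ such that, for every history $z$, every $t\in[0,1]^R$ and every $g\in S$,
\begin{align}
\norm{gF(\phi_g(z(t)))-F(z(t))}&<\eta,\label{C1}\\
\norm{\nabla(F\circ z)(t)}_{\tr}&<\eta.\label{C2}
\end{align}
\end{Def}

The proof of the next statement occupies Section 3.

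\begin{Th}\label{control}
For every $S$ and every $\eta>0$, an $\eta$-control map exists for some $R$.
\end{Th}

\subsection{Smoothing Operators}

We begin the proof of Theorem \ref{framework}. By suspending and passing to matrices, it suffices to treat the $K_1$-class of an invertible element $1+b$ with $b\in\A(G,D)$. After a small change of $b$, we may assume that $b$ is a finite sum with regular coefficients. Choose another such sum $b'$ so that
$$r=b+b'+bb',\qquad r'=b+b'+b'b$$
have norm less than $1/10$. Let $S_1$ be a finite symmetric set containing $e$ and the supports of $b$ and $b'$, and put $S=S_1^2$. For $g,h\in S_1$, put
$$c_{g,h}=b_g\,g(b'_h),\qquad c'_{g,h}=b'_g\,g(b_h).$$
Let $\Lambda\ge1$ bound the Lipschitz constants of $\xi\mapsto\beta_\xi(a)$, where $a$ runs over these elements and the coefficients of $b$ and $b'$. The same bound holds for their translates.

Let $\theta,\eta\in(0,1)$. They will be fixed after \eqref{majorant}, in terms of $b$, $b'$ and $\Lambda$ only. Take $R$ and an $\eta$-control map $F$.

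A \emph{perturbed move} is a map
$$\psi(t,z)=\phi^t_{g,x}(z)+\zeta+t\zeta',\qquad \norm\zeta_\infty,\norm{\zeta'}_\infty\le\varepsilon.$$
There are finitely many histories, and $[0,1]^R$ is compact. So we can fix $\varepsilon\in(0,1/4)$ such that \eqref{C1} and \eqref{C2} remain true when all the moves in them, including $\phi_g=\phi^0_{g,e}$, are perturbed. A composite of $R$ perturbed moves is still independent of its input. Every perturbed move sends the box
$$Z=\{z\in V:\norm{z_j}_\infty\le2j\text{ for all }j\}$$
into a fixed compact subset of its interior.

Let $\zeta,\zeta'$ be independent random vectors in $V$ with the same smooth density, supported where $\norm\cdot_\infty\le\varepsilon$. For a differential form $\omega$ on $Z$, define
$$P_g\omega=\E\,(\phi_g+\zeta)^*\omega\quad(g\in S),\qquad
I_{g,h}\omega=\E\int_0^1\iota_{\partial_t}\psi_{g,h}^*\omega\,dt\quad(g,h\in S_1).$$
Here $\psi_{g,h}(t,z)=\phi^t_{gh,h^{-1}}(z)+\zeta+tL_h\zeta'$, and $L_h$ is the linear part of $\phi_h$. This is a perturbed move, because $L_h$ does not increase $\norm\cdot_\infty$. By \eqref{ends} and the homotopy formula,
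\begin{equation}\label{chain}
dP_g=P_gd,\qquad dI_{g,h}+I_{g,h}d=P_gP_h-P_{gh}.
\end{equation}

Because of the average over $\zeta$, the operators $P_g$ and $I_{g,h}$ have smooth kernels, which vanish when the second variable is near $\partial Z$. The same then holds for their composites with $d$ on either side. Let $\K$ be the algebra of compact operators on the Hilbert space $\mathcal H$ of complex $L^2$-forms on $Z$, with the trivial $G$-action. An integral operator with a continuous $D'$-valued kernel belongs to $\K\otimes D'$.

\subsection{A Path in the Crossed Product}

For $s\in[0,1]$ and a regular $a\in D$, let $\hat a$ be the smooth function
$$\hat a(z)=\beta_{sF(z)}(a)$$
on $Z$. We suppress $s$ in this notation. For a sum $a=\sum_{g\in S}a_gu_g$ with regular coefficients, put $\tilde a=\sum_g\hat a_gP_gu_g$. Put also
$$k=-\sum_{g,h}\hat c_{g,h}I_{g,h}u_{gh},\qquad k'=-\sum_{g,h}\hat c'_{g,h}I_{g,h}u_{gh},$$
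and
$$X=\begin{pmatrix}\theta^{-1}d&1\\1&-\theta^{-1}d\end{pmatrix},\qquad
W_s=\begin{pmatrix}\theta k&\tilde b\\ \tilde b'&-\theta k'\end{pmatrix}.$$
Although $X$ is unbounded, $W_s$, $XW_s$ and $W_sX$ are continuous paths in $\A(G,M_2(\K)\otimes D')$. The path we need is
\begin{equation}\label{Y}
Y_s=1+XW_s=1+\begin{pmatrix}dk+\tilde b'&\theta^{-1}d\tilde b-\theta k'\\ \theta k-\theta^{-1}d\tilde b'&\tilde b+dk'\end{pmatrix},
\end{equation}
where the products with $d$ are composites of operators. Since $X^2=1$ on smooth forms,
\begin{equation}\label{left}
(1+W_sX)Y_s=1+N,\qquad N=XW_s+W_sX+W_s^2.
\end{equation}

To expand $N$, put $E_g(a)=P_g\,g(\hat a)-\widehat{g(a)}\,P_g$. By equivariance of the family,
\begin{equation}\label{Edef}
(E_g(a)\omega)(z)=\E\Big[\big(\beta_{sgF(\phi_g(z)+\zeta)}(g(a))-\beta_{sF(z)}(g(a))\big)\,\big((\phi_g+\zeta)^*\omega\big)(z)\Big].
\end{equation}
Using \eqref{chain}, we find
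\begin{align*}
N_{11}&=dk+kd+\tilde b+\tilde b'+\tilde b\tilde b'+\theta^2k^2\\
&=\tilde r-\sum_{g,h}(d\hat c_{g,h})\wedge I_{g,h}u_{gh}+\sum_{g,h}\hat b_gE_g(b'_h)P_hu_{gh}+\theta^2k^2,\\
N_{12}&=\theta^{-1}\sum_g(d\hat b_g)\wedge P_gu_g+\theta(k-k'+k\tilde b-\tilde bk').
\end{align*}
Exchanging primed and unprimed letters gives $N_{22}$ and $-N_{21}$.

Every term in these formulas is a scalar, times one or two operators from the following list, times some $u_g$:
$$\begin{array}{c|c|c|c|c}
\text{operator }T&P_g&\hat aP_g,\ \hat aI_{g,h}&(d\hat a)\wedge P_g,\ (d\hat a)\wedge I_{g,h}&\hat aE_g(a')\\ \hline
\text{weight }w(T)&2&2\norm a&2\Lambda\eta&2\norm a\Lambda\eta
\end{array}$$
We discard terms with $a=0$. The finitely many operators that occur are called \emph{elementary}. So are their translates under the action of $G$ on $D'$, which receive the same weights.

The weights are not bounds for the individual norms. They do control long products.

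\begin{Lemma}\label{words}
There is a constant $C$ such that
$$\norm{T_1\cdots T_m}\le C\,w(T_1)\cdots w(T_m)$$
for every $m\ge1$ and all elementary operators $T_1,\dots,T_m$.
\end{Lemma}

\begin{proof}
Constants in this proof may depend on $R$, $F$ and all other choices, but not on $m$ or the $T_i$. The weights are bounded below, and the elementary operators map $L^2$-forms to continuous forms with uniformly bounded norm. So it suffices to prove the estimate for the supremum norm on continuous $D'$-valued forms.

Each $T_i$ has one of the two forms
$$T_i\omega=\E\big[\alpha_i\wedge\psi_i(0,\cdot)^*\omega\big],\qquad
T_i\omega=\E\Big[\alpha_i\wedge\int_0^1\iota_{\partial_t}\psi_i^*\omega\,dt\Big].$$
Here $\psi_i$ is a random perturbed move, and $\alpha_i$ is a form of degree $0$ or $1$ on $Z$, which may depend on the perturbation. Let $A$ be the set of indices of the second kind. Take the perturbations independent, and define $y_i:[0,1]^m\times Z\to Z$ by
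$$y_0(t,z)=z,\qquad y_i(t,z)=\psi_i(t_i,y_{i-1}(t,z)).$$
Write
$$\Theta=y_0^*\alpha_1\wedge\dots\wedge y_{m-1}^*\alpha_m\wedge y_m^*\omega=\sum_{B\subseteq\{1,\dots,m\}}dt_B\wedge\Theta_B,$$
where the $\Theta_B$ contain no $dt_l$. Induction on $m$ gives
\begin{equation}\label{iterated}
T_1\cdots T_m\omega=\pm\,\E\int_{[0,1]^A}\Theta_A\,dt_A,
\end{equation}
with $t_l=0$ for $l\notin A$. We estimate $\Theta_A$ pointwise.

Give $V$ its standard Euclidean structure. Give $\R^m$ the one for which
$$\tau_l=t_1+\dots+t_l,\qquad 1\le l\le m,$$
are orthonormal coordinates. Then, with $\partial/\partial t_{m+1}=0$,
$$\norm{dt_l}\le\sqrt2,\qquad dt_1\wedge\dots\wedge dt_m=d\tau_1\wedge\dots\wedge d\tau_m,\qquad
\frac\partial{\partial\tau_l}=\frac\partial{\partial t_l}-\frac\partial{\partial t_{l+1}}.$$
At a given point, the forms with values in the unitization of $D'$ make up a Hilbert module. We measure a form by the norm of left exterior multiplication on this module. This norm is submultiplicative and dominates each coefficient in an orthonormal basis. A $1$-form $\sum_j\ell_j\otimes a_j$ has norm at most $\sum_j\norm{\ell_j}\norm{a_j}$. Up to sign, $\Theta_A$ is the coefficient of $d\tau_1\wedge\dots\wedge d\tau_m$ in $dt_{A^c}\wedge\Theta$. Hence its coefficients have norm at most
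\begin{equation}\label{product}
2^m\,\norm{y_m^*\omega}\prod_{i=1}^m\norm{y_{i-1}^*\alpha_i}.
\end{equation}

Each $y_i$ depends on at most $R$ of the variables $t_l$, and its derivatives are uniformly bounded. So $\norm{y_m^*\omega}\le C\norm\omega_\infty$, and $\norm{y_{i-1}^*\alpha_i}\le C$ for $i\le R$.

Now let $i>R$. Then $y_{i-1}$ does not depend on $z$, and it is a perturbed history in the variables $(t_{i-1},\dots,t_{i-R})$. We claim that
$$\norm{y_{i-1}^*\alpha_i}\le w(T_i)/2.$$
This is clear if $\alpha_i$ is $1$ or $\hat a$. For $\hat aE_g(a')$ it follows from \eqref{Edef} and \eqref{C1}. Suppose that $\alpha_i=d\hat a$. In the coordinates $\tau_l$, the nonzero columns of the differential of $F\circ y_{i-1}$ are, up to sign, among the columns in \eqref{C2}. So this differential has a singular value decomposition $\sum_j\sigma_j\,\ell_j\otimes v_j$, with unit covectors $\ell_j$, unit vectors $v_j\in H$ and $\sum_j\sigma_j<\eta$. By the chain rule,
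$$y_{i-1}^*d\hat a=\sum_j\sigma_j\,\ell_j\otimes a_j,\qquad \norm{a_j}\le\Lambda.$$
Its norm is at most $\Lambda\eta$. Translating the coefficients by $G$ changes none of these bounds, so the claim holds. The lemma now follows from \eqref{iterated} and \eqref{product}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{framework}]
In each term of the four entries of $N$, replace the scalar by its absolute value, each elementary operator by its weight, and $u_g$ by $g$. Let $\nu\in\C G$ be the sum of the results. The terms $\tilde r$ and $\tilde r'$ contribute $2|r|+2|r'|$. Every other term carries a factor $\eta$, $\eta/\theta$, $\theta$ or $\theta^2$. Hence
\begin{equation}\label{majorant}
\norm{\lambda(\nu)}\le2\norm r+2\norm{r'}+C_0(\theta+\eta/\theta),
\end{equation}
where $C_0$ depends only on $b$, $b'$ and $\Lambda$. In particular, $C_0$ does not depend on $R$ or $F$. We fix $\theta$, and then $\eta$, so that the right side is less than $1$.

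Expand $N^n$ and move all the $u_g$ to the right. Lemma \ref{words} gives $|N^n|\le C\nu^n$ coefficientwise, so $\norm{N^n}\le C\norm{\lambda(\nu)}^n$. Thus $1+N$ is invertible, and by \eqref{left} every $Y_s$ is left invertible.

Since $F$ takes values in the unit sphere, $W_1=0$ and $Y_1=1$. In a Banach algebra, the invertible elements are open and closed among the left invertible ones. So every $Y_s$ is invertible.

Let $\Pi$ be the projection of $\mathcal H\oplus\mathcal H$ onto $\mathcal H^{odd}\oplus\mathcal H^{even}$. By \eqref{Y}, it commutes with $Y_s$. So $1+\Pi XW_s$ is a path of invertibles, and $1+\Pi XW_0$ has trivial $K_1$-class.

It remains to identify this class. For $0\le j\le R$, let $\mathcal H_j\subseteq\mathcal H$ consist of the forms pulled back from the first $j$ slots. Then $\mathcal H_R=\mathcal H$, and $\mathcal H_0$ consists of the constant functions. For $j\ge1$, the operators $P_g$, $I_{g,h}$, $dP_g$ and $dI_{g,h}$ map $\mathcal H_j$ into $\mathcal H_{j-1}$. On $\mathcal H_0$, the first is the identity and the others vanish.

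At $s=0$, all the functions $\hat a=\beta_0(a)$ are constant. Hence $1+\Pi XW_0$ is block triangular for this finite filtration. By \eqref{Y}, its diagonal part is $1+q\otimes\beta_0(b)$, where $q$ is the rank one projection onto $0\oplus\mathcal H_0$. Scaling the off-diagonal blocks to zero gives a path of invertibles. So $1+q\otimes\beta_0(b)$ has trivial class. By stability (Lemma \ref{formal}), $(\beta_0)_*[1+b]=0$.
\end{proof}

\begin{Rem}
The error terms $\tilde r$ and $\tilde r'$ cannot be made small by choosing $\theta$ and $\eta$. They are controlled by $\norm{\lambda(|r|)}$ and $\norm{\lambda(|r'|)}$, which may be much larger than the norms of $r$ and $r'$ in $D\rtimes_rG$. This is why the argument does not apply to reduced crossed products.
\end{Rem}

\section{Gibbs Measures, Covering Numbers, and Control Maps}

This section proves Theorem \ref{control} in three steps. We first construct a map $\xi$ that satisfies \eqref{C1} and has $\norm{\nabla(\xi\circ z)}_{HS}\le CR^{-1/2}$. This only gives a bounded trace norm. We then show that the values of $\xi$ on histories have small covering numbers. Finally, we use those numbers to modify $\xi$ so that the trace norm becomes small.

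Fix a left invariant metric $\dist$ on $G$ such that $\sum_y\exp(-|y|)<\infty$, where $|y|=\dist(e,y)$. For example, embed $G$ in a two-generator group and take twice the word metric. Put $L=1+\max_{g\in S}|g|$. Fix smooth functions $\sigma,\chi\ge0$ on $\R$, supported in $[\frac14,\frac12]$ and $[0,\frac14]$ respectively, with $\int\sigma=3$ and $\int\chi^2=1$.

In this section, $C$ denotes constants that depend only on these choices and on $S$. We take $R$ so large that $R^{-1}\sum_{j=1}^R\sigma(j/R-u)\ge2$ whenever $|u|\le\frac14$.

\subsection{Gibbs Measures}

Let $\Omega=\{y\in G:|y|\le5LR\}$, a finite set.

\begin{Def}
For $z\in V$, $u\in\R$ and $y\in G$, put
$$f_u(z)(y)=\frac1R\sum_{j=1}^R\sigma\Big(\frac jR-u\Big)\sum_xz_j(x)\dist(x,y).$$
Let $\gamma_u(z)$ be the probability measure on $\Omega$ proportional to $\exp(-f_u(z))$, and put
$$\gamma(z)=\int\chi(u)^2\gamma_u(z)\,du,\qquad \xi(z)=\sqrt{\gamma(z)}\in\R^\Omega\subseteq H.$$
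\end{Def}

The map $\xi$ is smooth and takes values in the unit sphere. We will use the inequality $\norm{\sqrt\gamma-\sqrt{\gamma'}}_2^2\le\norm{\gamma-\gamma'}_1$.

The average over $u$ makes $\xi$ almost equivariant.

\begin{Lemma}\label{equiv}
If $z$ is a value of a history and $g\in S$, then $\norm{g\xi(\phi_g(z))-\xi(z)}\le CR^{-1/2}$.
\end{Lemma}

\begin{proof}
The slots of $z$ are probability measures on the ball of radius $LR$. So, for $|u|\le\frac14$ and $|y|\ge5LR-L$,
$$f_u(z)(y)-f_u(z)(e)\ge2(|y|-2LR)\ge|y|+R-1.$$
Hence the normalizations of $\exp(-f_u(z))$ on $\Omega$ and on $g\Omega$ differ by at most $C\exp(-R)$ in $\ell^1$.

For $u\in[0,\frac14]$ we have $f_u(\phi_g(z))(g^{-1}y)=f_{u-1/R}(z)(y)$. Therefore
\[
\norm{g\gamma(\phi_g(z))-\gamma(z)}_1\le C\exp(-R)+\int\big|\chi(u+1/R)^2-\chi(u)^2\big|\,du\le C/R.\qedhere
\]
\end{proof}

To differentiate along a history, we need a formula for $f_u(z(t))$. For $n\in\Z$ and $u\in[0,\frac14]$, put
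$$w_u(n)=\frac1R\sum_{j\ge n}\sigma\Big(\frac jR-u\Big).$$
If $\Delta$ is the forward difference in $n$, then $\Delta w_u(n)=-R^{-1}\sigma(n/R-u)$. Hence
\begin{equation}\label{differences}
|\Delta w_u|,\ |\Delta\partial_uw_u|\le C/R,\qquad |\Delta^2w_u|,\ |\Delta^2\partial_uw_u|\le C/R^2.
\end{equation}
Given $t\in[0,1]^R$, let $\epsilon_1,\dots,\epsilon_R$ be independent $\{0,1\}$-valued random variables with means $t_1,\dots,t_R$. Put $s_l=\epsilon_1+\dots+\epsilon_l$, with $s_0=0$.

\begin{Lemma}\label{expansion}
For each history $z$ there are integers $k_i$, indices $l_i\in\{0,\dots,R-1\}$ and functions $a_i:G\to[-2L,2L]$, for $1\le i\le2R$, such that
\begin{equation}\label{abel}
f_u(z(t))=w_u(1)\dist(e,\cdot)+\sum_{i=1}^{2R}\E\,w_u(k_i+s_{l_i})\,a_i
\end{equation}
for all $t$ and all $u\in[0,\frac14]$. Each value of $l_i$ occurs twice.
\end{Lemma}

\begin{proof}
The history is affine in each $t_l$, so $z(t)=\E\,z(\epsilon)$. Put $p_l=g_1^{-1}\cdots g_{l-1}^{-1}$ and $q_l=p_lx_l$. The slots of $z(\epsilon)$ are the point masses at the first $R$ entries of the list $p_1,q_1,p_2,q_2,\dots$, from which $q_l$ is deleted when $\epsilon_l=0$.

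The point $p_l$ has position $n_l=l+s_{l-1}$. In $f_u(z(\epsilon))$, the weight of $p_l$ is therefore $w_u(n_l)-w_u(n_l+1)$, and the weight of $q_l$ is $w_u(n_l+1)-w_u(n_{l+1})$. The latter is zero when $q_l$ is deleted. Since $w_u(n_{R+1})=0$, summation by parts gives
\begin{align*}
f_u(z(\epsilon))={}&w_u(1)\dist(e,\cdot)+\sum_{l=1}^Rw_u(n_l+1)\big(\dist(q_l,\cdot)-\dist(p_l,\cdot)\big)\\
&+\sum_{l=2}^Rw_u(n_l)\big(\dist(p_l,\cdot)-\dist(q_{l-1},\cdot)\big).
\end{align*}
We have $\dist(p_l,q_l)\le L$ and $\dist(q_{l-1},p_l)\le2L$. Add a zero term with $l_i=0$, and take expectations.
\end{proof}

We can now estimate all the columns of $\nabla(\xi\circ z)$.

\begin{Lemma}\label{HS}
For every history $z$ and every $t$, we have $\norm{\nabla(\xi\circ z)(t)}_{HS}\le CR^{-1/2}$.
\end{Lemma}

\begin{proof}
We show that each of the $R+1$ columns has norm at most $C/R$. We omit $z(t)$ from the notation, and take supremum norms over $\Omega$. For any directional derivative $\partial$ in the variables $(t,u)$,
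\begin{equation}\label{logder}
|\partial\gamma_u|=\gamma_u\,\big|\partial f_u-\langle\gamma_u,\partial f_u\rangle\big|\le2\norm{\partial f_u}_\infty\,\gamma_u.
\end{equation}

Let $1\le l\le R$. The derivative $\partial_l\,\E\,w_u(k_i+s_{l_i})$ equals $\E\,\Delta w_u(k_i+s_{l_i}-\epsilon_l)$ if $l\le l_i$, and is zero otherwise. By \eqref{differences}, the result of applying $\partial_l-\partial_{l+1}$ to $\E\,w_u(k_i+s_{l_i})$ is zero if $l_i<l$, at most $C/R$ in size if $l_i=l$, and at most $C/R^2$ in size if $l_i>l$. So \eqref{abel} gives
$$\norm{(\partial_l-\partial_{l+1})f_u}_\infty\le C/R.$$
By \eqref{logder}, $|(\partial_l-\partial_{l+1})\gamma|\le C\gamma/R$. Hence $\norm{(\partial_l-\partial_{l+1})\xi}\le C/R$.

The remaining column is $-\partial_1\xi$. Let $f^0_u$ be the value of $f_u$ at $t_1=0$. The definition of a move gives
$$f_u=(1-t_1)f^0_u+t_1f^0_{u-1/R}.$$
All the distances involved are at most $6LR$, so $\norm{\partial_u^2f^0_u}_\infty\le CR$. By Taylor's theorem,
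$$\norm{(\partial_1+R^{-1}\partial_u)f_u}_\infty\le C/R.$$
Apply \eqref{logder}, integrate by parts in $u$, and use the Cauchy--Schwarz inequality. This gives, pointwise on $\Omega$,
$$|\partial_1\gamma|\le\frac CR\,\gamma+\frac2R\Big|\int\chi\chi'\gamma_u\,du\Big|\le\frac CR\,\gamma+\frac2R\,\gamma^{1/2}\Big(\int(\chi')^2\gamma_u\,du\Big)^{1/2}.$$
Dividing by $2\sqrt\gamma$ and taking the $\ell^2$-norm, we get $\norm{\partial_1\xi}\le C/R$.
\end{proof}

\subsection{Covering Numbers}

A history has $R$ parameters, so one might expect to need about $\delta^{-R}$ balls of radius $\delta$ to cover its image under $\xi$. In fact the exponential rate does not depend on $\delta$.

\begin{Lemma}\label{cover}
Let $\delta>0$. For all sufficiently large $R$, there is a set $\cN\subseteq\R^\Omega$ of at most $(3|S|^2)^R$ nonnegative unit vectors such that $\xi(z(t))$ is within $\delta$ of $\cN$ for every history $z$ and every $t$.
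\end{Lemma}

\begin{proof}
Put $m_l=\lfloor t_1+\dots+t_l\rfloor$. Its increments are $0$ or $1$, so there are at most $|S|^{2R}2^R$ choices for the history and the sequence $(m_l)$. Fix one choice. Let $f^*_u$ be the right side of \eqref{abel} with $m_{l_i}$ in place of $s_{l_i}$, and let $\gamma^*_u$ be the normalization of $\exp(-f^*_u)$ on $\Omega$. Then
$$v(u,y):=f_u(z(t))(y)-f^*_u(y)=\frac1{2R}\sum_{i=1}^{2R}c_i(u)a_i(y),$$
where
$$c_i(u)=2R\,\big(\E\,w_u(k_i+s_{l_i})-w_u(k_i+m_{l_i})\big).$$

For integers $k$ and $j$, \eqref{differences} gives
$$|w_u(k+j)-w_u(k)-j\Delta w_u(k)|\le Cj^2/R^2,$$
and likewise for $\partial_uw_u$. Also $|\E(s_l-m_l)|\le1$ and $\E(s_l-m_l)^2\le R+1$. It follows that $|c_i|\le C$ and $|c_i'|\le C$ on $[0,\frac14]$.

Let $n\ge1$. The functions on $[0,\frac14]$ that satisfy these two bounds have a finite $1/n$-net $\mathcal C_n$ in the supremum norm, and it does not depend on $R$. Give $[0,\frac14]\times\Omega$ the probability measure $\pi=\chi(u)^2\gamma^*_u(y)\,du$. Choose $i_1,\dots,i_n$ independently and uniformly in $\{1,\dots,2R\}$. The expected squared $L^2(\pi)$-distance from $\frac1n\sum_jc_{i_j}a_{i_j}$ to $v$ is at most $C/n$. So there is a function
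$$v'=\frac1n\sum_{j=1}^n\bar c_j\,a_{i_j},\qquad \bar c_j\in\mathcal C_n,$$
with $\norm{v-v'}_{L^2(\pi)}\le Cn^{-1/2}$. There are at most $(2R|\mathcal C_n|)^n$ functions of this form.

Define $\gamma'_u$, $\gamma'$ and $\xi'$ from $f^*+v'$ in the way that $\gamma_u$, $\gamma$ and $\xi$ are defined from $f=f^*+v$. Both $v$ and $v'$ are bounded by $C$, so
$$\norm{\gamma_u-\gamma'_u}_1\le C\sum_y\gamma^*_u(y)\,|v(u,y)-v'(u,y)|.$$
Integrating against $\chi^2$ gives $\norm{\gamma-\gamma'}_1\le Cn^{-1/2}$, and hence $\norm{\xi(z(t))-\xi'}\le Cn^{-1/4}$.

Fix $n$, independently of $R$, so that this is at most $\delta$. Let $\cN$ consist of all the vectors $\xi'$. For large $R$,
\[
|\cN|\le|S|^{2R}2^R(2R|\mathcal C_n|)^n\le(3|S|^2)^R.\qedhere
\]
\end{proof}

\subsection{Control Maps}

The next lemma concerns only Euclidean space. Near a finite set, it approximates the identity by a map with a small differential, and the bound is independent of the dimension.

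\begin{Lemma}\label{flatten}
Let $\cN$ be a nonempty subset of a finite dimensional Euclidean space $E$, with $\log|\cN|\le M$, where $M>0$. Let $0<\delta<\rho$. There is a smooth map $\Psi$ from $E$ to the convex hull of $\cN$ such that, at every point $\xi$ within $\delta$ of $\cN$,
$$\norm{\Psi(\xi)-\xi}\le\sqrt2\rho,\qquad \norm{D\Psi(\xi)}_{HS}^2\le\frac{2M}{\log(\rho/\delta)}.$$
\end{Lemma}

\begin{proof}
For a probability measure $\pi$ on $\cN$ with mean $\bar\pi$ and covariance $\Sigma_\pi$, put
$$q(\pi)=\tfrac12\norm{\xi-\bar\pi}^2+\tfrac12\sum_{v\in\cN}\pi_v\norm{\xi-v}^2=\norm{\xi-\bar\pi}^2+\tfrac12\tr\Sigma_\pi.$$
The first expression shows that $q$ is convex. So, for $\kappa>0$, the function
$$\pi\mapsto\kappa q(\pi)+\sum_v\pi_v\log\pi_v$$
has a unique minimizer $\pi_\kappa$. It has full support, and it is the only critical point. Let $\Psi_\kappa(\xi)$ be its mean, $\Sigma$ its covariance, and $U(\kappa)$ the minimum value. The critical point equation is
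$$(\pi_\kappa)_v\ \propto\ \exp\Big(\kappa\langle2\xi-\Psi_\kappa(\xi),v\rangle-\frac\kappa2\norm v^2\Big).$$
Regard the mean of the right side as a function of $2\xi-\Psi_\kappa(\xi)$. Its differential is $\kappa\Sigma$. Since $1+\kappa\Sigma$ is invertible, the implicit function theorem shows that $\Psi_\kappa(\xi)$ is smooth in $(\kappa,\xi)$, and that
$$D\Psi_\kappa=2\kappa\Sigma(1+\kappa\Sigma)^{-1}.$$
As $\pi_\kappa$ is a critical point, $U'(\kappa)=q(\pi_\kappa)$. Since $(2x/(1+x))^2\le x$ for $x\ge0$, we get
\begin{equation}\label{HSbound}
\norm{D\Psi_\kappa}_{HS}^2\le\kappa\tr\Sigma\le2\kappa U'(\kappa).
\end{equation}

Now let $\xi$ be within $\delta$ of $\cN$. Comparison with the point mass at a nearest point gives
$$\kappa q(\pi_\kappa)-M\le U(\kappa)\le\kappa\delta^2.$$
Put $\kappa_0=M/\rho^2$ and $\kappa_1=M/\delta^2$. For $\kappa\in[\kappa_0,\kappa_1]$, we obtain $|U(\kappa)|\le M$ and
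$$\norm{\Psi_\kappa(\xi)-\xi}^2\le q(\pi_\kappa)\le2\rho^2.$$
By \eqref{HSbound},
$$\int_{\kappa_0}^{\kappa_1}\norm{D\Psi_\kappa(\xi)}_{HS}^2\,\frac{d\kappa}\kappa\le2\big(U(\kappa_1)-U(\kappa_0)\big)\le4M.$$
By convexity, the average
$$\Psi=\frac1{2\log(\rho/\delta)}\int_{\kappa_0}^{\kappa_1}\Psi_\kappa\,\frac{d\kappa}\kappa$$
has both required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{control}]
We may assume $\eta<1$. Put $\rho=\eta/12$, and let $0<\delta<\rho$. For large $R$, take $\cN$ from Lemma \ref{cover}. Take $\Psi$ from Lemma \ref{flatten}, with $E=\R^\Omega$ and $M=R\log(3|S|^2)$. A convex combination of nonnegative unit vectors is nonzero, so
$$F=\frac{\Psi\circ\xi}{\norm{\Psi\circ\xi}}$$
is smooth on $V$.

At a value of a history, $\norm{F-\xi}\le3\rho$ and $\norm{\Psi\circ\xi}\ge\frac12$. If $z$ is such a value, then so is $\phi_g(z)$. By Lemma \ref{equiv}, the left side of \eqref{C1} is therefore at most $\eta/2+CR^{-1/2}$.

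The differential of $v\mapsto v/\norm v$ has norm at most $1/\norm v$. By Lemmas \ref{HS} and \ref{flatten},
$$\norm{\nabla(F\circ z)}_{\tr}\le2\norm{D\Psi}_{HS}\norm{\nabla(\xi\circ z)}_{HS}\le\frac C{\sqrt{\log(\rho/\delta)}}.$$
The constant depends on neither $R$ nor $\delta$. Choose $\delta$ so that this bound is less than $\eta$, and then choose $R$ sufficiently large.
\end{proof}

\section{Proof of Theorems \ref{unconditional} and \ref{main} and their applications}

\subsection{The Bott Homomorphisms}

We use the following published results.

\smallskip
\noindent(A) The map $\mu_D$ is natural in $D$. Its composite with $K_*(\A(G,D))\to K_*(D\rtimes_rG)$ is the Baum--Connes map. It is an isomorphism when $D$ is a proper $G$-$C^*$-algebra. See \cite[\S1.7]{Laf}.

\smallskip
\noindent(B) The functor $\Ktop_*(G;-)$ takes all equivariant extensions to six-term exact sequences. See \cite[\S4]{CE}, which rests on \cite{KS}.

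\smallskip
\noindent(C) Let $\B$ be the Higson--Kasparov--Trout algebra of $\mathbb H=H\oplus H$. It is the direct limit of the algebras $C_0(\R)\hat\otimes C_0(E,\operatorname{Cliff}E)$ over the finite dimensional subspaces $E\subseteq\mathbb H$. We forget its grading. It is a nuclear $G$-$C^*$-algebra with the following properties; see \cite{HKT} and \cite[\S\S4--6]{HK}.
\begin{itemize}
\item For $\xi\in\mathbb H$ there is a Bott homomorphism $B_\xi:C_0(\R)\to\B$ centered at $\xi$, and $g\circ B_\xi=B_{g\xi}$. For $\xi\in E$, it is given by $B_\xi(f)=f(C_E-c(\xi))$. Here $C_E$ is a fixed unbounded self-adjoint multiplier, and $c(\xi)$ is Clifford multiplication.
\item Give $\mathcal X=[0,\infty)\times\mathbb H$ the weakest topology for which $(t,v)\mapsto v$ is weakly continuous and $t^2+\norm v^2$ is continuous. Then $C_0(\mathcal X)$ is an invariant central subalgebra of $\B$. For even $f$, the element $B_\xi(f)$ is the function $f\big((t^2+\norm{v-\xi}^2)^{1/2}\big)$ on $\mathcal X$.
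\item The class of $B_0$ has a left inverse in equivariant $E$-theory.
\end{itemize}
Only the linear action of $G$ on $\mathbb H$ occurs in (C), so no assumption on $G$ is needed.

By Lemma \ref{formal} and (B), both the source and the target of $\mu_D$ are functorial for equivariant $E$-theory \cite{GHT}, and $\mu$ is natural for its morphisms. We recall why. After suspension and stabilization, a morphism is an equivariant asymptotic morphism from some $D_1$ to some $D_2$. This gives an extension $D_3\to D_1$ with contractible kernel $C_0([1,\infty),D_2)$, together with an evaluation map $D_3\to D_2$. Both functors invert $D_3\to D_1$, and the morphism acts through these two $*$-homomorphisms. Similarly, $\mu$ commutes with boundary maps, which are defined by mapping cones.

The algebra $\B$ need not be proper, but it has a large proper ideal.

\begin{Lemma}\label{proper}
The set $\mathcal U=\{(t,v)\in\mathcal X:\norm v>t\}$ is open, and $G$ acts properly on it.
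\end{Lemma}

\begin{proof}
Regard $v$ as a function $G\to\R^2$. For a finite set $T\subseteq G$, put
$$\mathcal U_T=\Big\{(t,v):2\sum_{y\in T}|v(y)|^2>t^2+\norm v^2\Big\}.$$
These sets are open and increase to $\mathcal U$, so each compact subset of $\mathcal U$ lies in one of them. We have $g\mathcal U_T=\mathcal U_{gT}$, and this set misses $\mathcal U_T$ if $gT\cap T=\emptyset$.
\end{proof}

Let $J$ be the ideal of $\B$ generated by $C_0(\mathcal U)$, and let $q:\B\to Q=\B/J$ be the quotient map. Put $\cS=C_0(-\frac13,\frac13)$. The inclusion $\cS\to C_0(\R)$ is a homotopy equivalence. For $\xi\in H=H\oplus0$, put $\beta_\xi=q\circ B_\xi|_{\cS}$.

\begin{Lemma}\label{vanish}
For every $D$, the map $\id\otimes\beta_0:D\otimes\cS\to D\otimes Q$ induces zero on $K_*(\A(G,-))$ and on $\Ktop_*(G;-)$.
\end{Lemma}

\begin{proof}
Let $f\in C_c^\infty(-\frac13,\frac13)$. By Fourier inversion and Duhamel's formula, $\xi\mapsto f(C_E-c(\xi))$ is smooth on $E$, with a Lipschitz constant that depends only on $f$. So the equivariant family $\id\otimes\beta_\xi$ has dense regular elements.

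Let $\norm\xi=1$. Choose an even function $f_1$ supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac13,\frac13]$. Wherever $B_\xi(f_1)$ is nonzero, we have $t<\frac12<\norm v$. So $B_\xi(f_1)\in C_0(\mathcal U)$, and $B_\xi(f)=B_\xi(f)B_\xi(f_1)\in J$ for all $f\in\cS$. Thus $\beta_\xi=0$. Theorem \ref{framework} gives the first assertion.

For the second, let $P$ be a proper cocompact $G$-space. Choose a real function $\varphi\in C_c(P)$ with $\sum_g\varphi(g^{-1}p)^2=1$ for all $p$. Then $\xi_p(g)=\varphi(g^{-1}p)$ defines a continuous equivariant map from $P$ to the unit sphere of $H$. The homomorphisms $\beta_{s\xi_p}$, for $0\le s\le1$, give an equivariant null-homotopy of
$$\id\otimes\beta_0:C_0(P)\otimes\cS\to C_0(P)\otimes Q.$$
Let $\mathbf b$ generate $KK_1(\C,\cS)$. Every element of $KK^G_*(C_0(P),D\otimes\cS)$ is an exterior product $x\times\mathbf b$. Its image is $x\times(\beta_0)_*\mathbf b$. By commutativity of the exterior product, this is, up to sign, the Kasparov product of $1_{C_0(P)}\times(\beta_0)_*\mathbf b$ with $x\times1_Q$. The first factor is zero by the null-homotopy.
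\end{proof}

\subsection{The Assembly Maps}

\begin{proof}[Proof of Theorem \ref{unconditional}]
Consider the extension
$$0\to D\otimes J\xrightarrow{\ i\ }D\otimes\B\to D\otimes Q\to0.$$
By Lemma \ref{proper} and (A), $\mu_{D\otimes J}$ is an isomorphism. Let $B_*$ denote the map induced by $\id\otimes B_0:D\otimes\cS\to D\otimes\B$ on either functor. By (C), it has a left inverse $\alpha_*$ that commutes with $\mu$.

Let $y\in K_*(\A(G,D\otimes\cS))$. By Lemma \ref{vanish} and exactness, $B_*y$ comes from $D\otimes J$. So $B_*y=\mu(i_*x')$ for some $x'$, and $y=\alpha_*B_*y=\mu(\alpha_*i_*x')$. Hence $\mu_{D\otimes\cS}$ is onto. By the suspension isomorphism, $\mu_D$ is onto. This holds for every $D$.

Now let $x\in\Ktop_*(G;D\otimes\cS)$ satisfy $\mu(x)=0$. By Lemma \ref{vanish}, $B_*x=i_*x'$ for some $x'$. Then $i_*\mu(x')=0$, so $\mu(x')=\partial y$ for some $y\in K_{*+1}(\A(G,D\otimes Q))$. We have just shown that $\mu_{D\otimes Q}$ is onto, so $y=\mu(x'')$. Injectivity of $\mu_{D\otimes J}$ gives $x'=\partial x''$. Thus $B_*x=0$, and $x=\alpha_*B_*x=0$. So $\mu_{D\otimes\cS}$ is injective, and therefore so is $\mu_D$.
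\end{proof}

Decay is used only to compare $\A(G)$ with $C^*_rG$. The argument is known; see \cite{Laf,Nica}.

\begin{Lemma}\label{compare}
If $G$ has subexponential decay, then $K_*(\A(G))\to K_*(C^*_rG)$ is an isomorphism.
\end{Lemma}

\begin{proof}
For $a\in\C G$ supported in the ball of radius $\rho$,
$$\norm{\lambda(|a|)}\le C_\epsilon\exp(\epsilon\rho)\norm a_2\le C_\epsilon\exp(\epsilon\rho)\norm{\lambda(a)}.$$
Apply this to the entries of the powers of a matrix $a\in M_n(\C G)$, and let $\epsilon\to0$. It follows that the spectral radius of $a$ in $M_n(\A(G))$ is at most $\norm{\lambda(a)}$.

If $a$ is invertible over $C^*_rG$, choose $a'\in M_n(\C G)$ with $\norm{\lambda(1-aa')}<1$ and $\norm{\lambda(1-a'a)}<1$. Then $aa'$ and $a'a$ are invertible over $\A(G)$, and so is $a$. By Nica's theorem \cite{Nica}, a continuous unital homomorphism of Banach algebras with dense image induces an isomorphism in $K$-theory if it detects the invertibility of all matrices over some dense subalgebra.
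\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Theorem \ref{unconditional}, Lemma \ref{compare} and (A).

For (2), let $x_g\in\Ktop_0(G)$ be the class induced from the trivial representation of the finite group $\langle g\rangle$. Then $\mu_r(x_g)=[p_g]$. For each $h$ of finite order, the degree zero part of the equivariant Chern character gives a homomorphism $\operatorname{ch}_h:\Ktop_0(G)\to\C$; see \cite{BCH,Luck}. It satisfies $\operatorname{ch}_h(x_g)\ne0$ exactly when $h$ is conjugate to a power of $g$. For $h\ne e$, it vanishes on the image of $K_0^G(EG)$.

We now use the triangularity argument of \cite{WY,Sam}. Let $g_1,\dots,g_n$ generate pairwise nonconjugate finite subgroups, and let $g_1$ have maximal order. Suppose that $\sum c_i[p_{g_i}]\in K_0(C^*_rG)$ lies in the image of $K_0^G(EG)$, with all $c_i\ne0$. Since $\mu_r$ is injective, $\sum c_ix_{g_i}$ also comes from $K_0^G(EG)$. For $i>1$, the element $g_1$ is not conjugate to a power of $g_i$. So
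$$\operatorname{ch}_{g_1}\Big(\sum c_ix_{g_i}\Big)=c_1\operatorname{ch}_{g_1}(x_{g_1})\ne0.$$
This forces $g_1=e$ and $n=1$.

The class $[p_e]=[1]$ does come from $K_0^G(EG)$, and the canonical trace shows that it has infinite order. This proves both assertions for $C^*_rG$. They follow for $C^*G$ by applying the map $C^*G\to C^*_rG$.
\end{proof}

\subsection{Applications}

We quote the results of Weinberger and Yu in the form given in \cite{Sam}.

\begin{Th}\label{WY}\cite{WY}
Let $M$ be a closed oriented manifold with fundamental group $G$.
\begin{enumerate}
\item Let $\dim M=4k-1$ with $k>1$. Suppose that $g_1,\dots,g_n\ne e$ have finite order, and that the $[p_{g_i}]$ generate a subgroup of $K_0(C^*G)$ of rank $n$ that meets the image of $K_0^G(EG)$ trivially. Then $S(M)$ has rank at least $n$.
\item Let $M$ be smooth and spin, with a metric of positive scalar curvature, and let $r_{fin}$ be the rank of $K_0^{fin}(C^*G)$. Then $P(M)$ has rank at least $r_{fin}-1$ if $\dim M=2k-1$ with $k>2$, and at least $r_{fin}$ if $\dim M=4k-1$ with $k>1$.
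\end{enumerate}
\end{Th}

\begin{proof}[Proof of Corollary \ref{manifolds}]
By Theorem \ref{main}(2) and its proof, generators of pairwise nonconjugate nontrivial finite cyclic subgroups satisfy the hypothesis of Theorem \ref{WY}(1). Moreover, $r_{fin}=\mathcal F_G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kadison}]
For torsion-free $G$, the canonical trace takes integer values on the image of $\mu_r$ \cite{Luck}. By Theorem \ref{main}(1), every projection in $C^*_rG$ has trace $0$ or $1$. The trace is faithful, and every idempotent is similar to a projection.
\end{proof}

\section{Groups with Subexponential Decay}

We close with examples. The class covered by Theorem \ref{main} has the following elementary properties.

\begin{Prop}\label{closure}
Finitely generated groups of subexponential growth have subexponential decay. Subexponential decay passes to subgroups and to finite direct products.
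\end{Prop}

\begin{proof}
If $a$ is supported in a finite set $T$, then $\norm{\lambda(a)}\le\norm a_1\le|T|^{1/2}\norm a_2$. This gives the first assertion. For a subgroup, restrict the length function. For $G_1\times G_2$, add the length functions. Given $a$, put $f(g)=\norm{\lambda_{G_2}(a(g,\cdot))}$. Then $\norm{\lambda(a)}\le\norm{\lambda_{G_1}(f)}$, and we apply the estimates for $G_1$ and $G_2$ in turn.
\end{proof}

Property (RD) is known for mapping class groups \cite{BM}, for all hierarchically hyperbolic groups \cite{BHS}, and for finitely generated groups that are hyperbolic relative to subgroups with (RD) \cite{DS}. Theorem \ref{main} and Proposition \ref{closure} therefore give:

\begin{Cor}
Let each of $G_1,\dots,G_n$ be a finitely generated group that is hierarchically hyperbolic, or is hyperbolic relative to subgroups with (RD), or has subexponential growth. Then every subgroup $G$ of $G_1\times\dots\times G_n$ satisfies the Baum--Connes conjecture, and
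$$K_0^{fin}(C^*_rG)\cong K_0^{fin}(C^*G)\cong\bigoplus_{i=1}^{\mathcal F_G}\Z.$$
\end{Cor}

\end{document}
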